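\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title[The Non-homogeneous Ricci--Stein Theorem]{On the Ricci--Stein Theorem: The Sharp Range of Dimensions in the Non-homogeneous Setting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B20. Secondary: 28A80, 11B30}
\keywords{Oscillatory singular integral, non-doubling measure, stopping cubes, fractal uncertainty principle, additive energy}

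\begin{document}

\begin{abstract}
Ricci and Stein proved that a Calder\'on--Zygmund operator on $\R^d$ remains bounded when its kernel is multiplied by $e^{iP(x,y)}$, uniformly over real polynomials $P$ of a given degree. We determine the dimensions in which this theorem extends to measures with $\mu(B(x,r))\le r^s$. It holds for all such measures if and only if $s\ge d-1/2$, and for all Ahlfors regular ones if and only if $s>d-1$. At $s=d-1/2$ the oscillation gives no decay on a single scale. We obtain decay in the number of scales on which the measure is dense, by a stopping time argument and the structure theory of sets with small sumset.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singular integrals with a polynomial phase, taken with respect to a general measure on $\R^d$. For Lebesgue measure, the basic result is the theorem of Ricci and Stein \cite{RS}: a factor $e^{iP(x,y)}$ in the kernel preserves $L^p$ boundedness, with a bound that does not involve the coefficients of $P$. For kernels without oscillation, the work of Nazarov--Treil--Volberg and Tolsa shows that Calder\'on--Zygmund theory needs nothing from the measure beyond an upper bound on the mass of balls; see \cite{NTV,NTV2,Tolsa}. Does the Ricci--Stein theorem hold in that generality?

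We answer this question in every dimension. Unlike the non-oscillatory theory, the answer depends on the codimension of the measure.

\begin{definition}
Let $0<s\le d$. A Radon measure $\mu$ on $\R^d$ has \emph{growth $s$} if $\mu(B(x,r))\le r^s$ for all $x$ and $r>0$. It is \emph{$s$-regular, with constant $\mathbf A$}, if in addition $\mu(B(x,r))\ge \mathbf A^{-1}r^s$ for $x\in\supp\mu$ and $0<r\le\diam\supp\mu$.
\end{definition}

An \emph{$s$-dimensional kernel} is a function $K$ which satisfies, for some $0<\eta\le1$,
\begin{align*}
|K(x,y)|&\le|x-y|^{-s}, && x\ne y,\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|&\le\frac{|x-x'|^\eta}{|x-y|^{s+\eta}}, && |x-x'|\le\tfrac12|x-y|.
\end{align*}
For a real polynomial $P$ on $\R^d\times\R^d$, set
\[
T_{P,\varepsilon}f(x)=\int_{|x-y|>\varepsilon}e^{iP(x,y)}K(x,y)f(y)\,d\mu(y),\qquad T_{P,*}f=\sup_{\varepsilon>0}|T_{P,\varepsilon}f|.
\]
Let $\mathbf T$ be the supremum over $\varepsilon$ of the norms of the operators $T_{0,\varepsilon}$ on $L^2(\mu)$.

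\begin{theorem}\label{t.main}
Let $\mu$ have growth $s$, and let $K$ be an $s$-dimensional kernel with $\mathbf T<\infty$. Assume that either
\begin{enumerate}
\item[(a)] $s\ge d-1/2$, or
\item[(b)] $s>d-1$ and $\mu$ is $s$-regular.
\end{enumerate}
Then, for $1<p<\infty$ and all real polynomials $P$ of degree at most $D$,
\[
\|T_{P,*}f\|_{L^p(\mu)}\le C(1+\mathbf T)\|f\|_{L^p(\mu)}.
\]
The constant depends only on $d,s,\eta,p,D$ and, in case \textup{(b)}, on $\mathbf A$.
\end{theorem}

Neither range can be enlarged, even for a bilinear phase.

\begin{theorem}\label{t.sharp}
Let $0<s<d-1/2$. There are a measure $\mu$ of growth $s$ and an $s$-dimensional kernel with $\mathbf T<\infty$ such that
\begin{equation}\label{e.fail}
\sup_{\lambda,\varepsilon>0}\|T_{\lambda x_1y_1,\varepsilon}\|_{L^p(\mu)\to L^p(\mu)}=\infty,\qquad 1<p<\infty.
\end{equation}
If $s\le d-1$, then $\mu$ can be taken $s$-regular. If $s=d-1$, then, up to constant factors, one can take surface measure on a $C^\infty$ graph and a Riesz kernel.
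\end{theorem}

For Lebesgue measure, bilinear phases were treated by Phong--Stein \cite{PS} and general polynomials in \cite{RS}. Later developments include the weak type estimate of Chanillo--Christ \cite{CC}, the sparse bounds of Krause--Lacey \cite{KL} for maximal truncations, and the recent work of Chen--Ji \cite{CJ} on rough kernels. These arguments rest on van der Corput estimates for the underlying measure. Extensions to spaces of homogeneous type either derive such estimates from a smooth structure, as in Gressman \cite{G}, or take them as an axiom, as in the Carleson theorem of Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{B+}. The Fourier transform of a measure in Theorem~\ref{t.main} need not tend to zero, so these estimates are not available. We know of no earlier Ricci--Stein theorem for general measures of growth $s<d$, or for general $s$-regular measures.

The closest results on a single scale are fractal uncertainty principles for regular measures. Dyatlov--Jin \cite{DJ} proved power decay on the line by Dolgopyat's method, and Backus--Leng--Tao \cite{BLT} extended it to higher dimensions. Our proof of case (b) adapts their argument. The use of additive energy in this subject is due to Dyatlov--Zahl \cite{DZ}; see also Cladek--Tao \cite{CT}. The main new point here is the endpoint $s=d-1/2$ without regularity, where power decay is false.

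\subsection*{Outline of the proof}
In \S\ref{s.stop} we stop at the cubes on which the phase begins to oscillate. Below them the operator is a perturbation of $T_{0,*}$. Above them it is a sum of single scale pieces $T_Q$, and we sum their absolute values. If $s>d-1/2$, or in case (b), the norm of $T_Q$ decays like a power of the oscillation on $Q$.

At the endpoint, a measure on a thin neighborhood of an arithmetic progression of hyperplanes may not see the oscillation at all. But such a measure has large density on only a few scales. We therefore assign to each point a \emph{rank} relative to $Q$. It counts the earlier scales on which the density near that point was comparable to the density near $Q$. We prove that $T_Q$ is small on points of high rank.

The proof is by an inverse theorem. Suppose that a matrix coefficient of $T_Q$ is large. We regard the functions $e^{iP(\cdot,y)}g$ as a family of accretive functions, and apply the stopping time of the local $Tb$ theorem which keeps averages away from zero; see Christ \cite{Christ} and Lacey--V\"ah\"akangas \cite[\S2]{LV}. This yields one set of points $y$ on which the averages are large on all scales at once. A second application, with the variables exchanged, yields a subset of the line with nearly maximal additive energy on many scales. By a theorem of Sanders \cite{S}, a large part of this set is efficiently covered by a generalized arithmetic progression, and a progression can look half-dimensional on only a few scales. The tools are collected in \S\ref{s.basic}, and the argument occupies \S\ref{s.main}.

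The other cases are in \S\ref{s.remaining}. Theorem~\ref{t.sharp} is proved in \S\ref{s.examples}, where the Chinese remainder theorem makes the phase imitate the sign of the kernel.

\subsection*{Notation}
We use the maximum norm on $\R^d$, and balls are closed. Cubes in a dyadic grid, and their concentric dilates $aQ$, are half-open. The side length of $Q$ is $\ell Q$ and its dyadic parent is $\widehat Q$. We write $\langle f,g\rangle=\int fg\,d\mu$. Constants $c,C>0$, and those implied by $\lesssim$, depend only on the parameters listed in Theorem~\ref{t.main}. When a number $0<\kappa\le1/2$ has been fixed, $X\lessapprox Y$ means $X\le\kappa^{-C}Y$. If this symbol occurs in the hypothesis of a lemma, the exponent in the conclusion may depend on the exponent in the hypothesis.

\section{The Stopping Cubes}\label{s.stop}

We use two standard facts about measures of growth $s$; see \cite{NTV} and \cite[Chapter~2]{Tolsa}. For $1<p<\infty$, the maximal function $Mf(x)=\sup_rr^{-s}\int_{B(x,r)}|f|\,d\mu$ is bounded on $L^p(\mu)$, and
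\begin{equation}\label{e.cotlar}
\|T_{0,*}f\|_{L^p(\mu)}\lesssim(1+\mathbf T)\|f\|_{L^p(\mu)}.
\end{equation}
The latter proves Theorem~\ref{t.main} if $P(x,y)=P_1(x)+P_2(y)$. From now on, we assume that $P$ is not of this form.

\subsection{The Size of the Phase}
For a cube $Q$ in the standard dyadic grid, define
\[
\lambda(Q)=(\ell Q)^2\max_{a,b}\sup_{7Q\times7Q}|\partial_{x_a}\partial_{y_b}P|>0.
\]
The suprema of a polynomial over a cube and over a fixed dilate of it are comparable. Hence $4\lambda(Q)\le\lambda(\widehat Q)\lesssim\lambda(Q)$, and
\begin{equation}\label{e.lambda}
\lambda(R)\lesssim(\ell R/\ell Q)^2\lambda(Q)\qquad\text{if }7R\cap7Q\ne\emptyset\text{ and }\ell R\le\ell Q.
\end{equation}
Let $\mathcal S$ consist of the maximal cubes with $\lambda(S)\le1$. These \emph{stopping cubes} partition $\R^d$. Let $\mathcal Q$ consist of all dyadic cubes which contain a stopping cube, so that $\lambda(Q)\gtrsim1$ for $Q\in\mathcal Q$. By \eqref{e.lambda}, two stopping cubes whose triples meet have comparable size. Thus the cubes $3S$, $S\in\mathcal S$, have bounded overlap. For $Q\in\mathcal Q$, set
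\[
T_Qf(x)=\mathbf 1_Q(x)\int_{3\widehat Q\setminus3Q}e^{iP(x,y)}K(x,y)f(y)\,d\mu(y).
\]
Here $3\widehat Q\subset7Q$, and $\ell Q\le|x-y|\le4\ell Q$ in the region of integration.

\subsection{Height and Rank}
Cubes with $\mu(7Q)=0$ can be ignored. The others are sorted into the collections
\[
\mathcal Q_h=\{Q\in\mathcal Q:\ 2^{-h-1}<(4\ell Q)^{-s}\mu(7Q)\le2^{-h}\},\qquad h=0,1,2,\dots
\]
By Schur's test,
\begin{equation}\label{e.schur}
\|T_Q\|_{L^q(\mu)\to L^q(\mu)}\lesssim2^{-h},\qquad Q\in\mathcal Q_h,\quad1\le q\le\infty.
\end{equation}

\begin{definition}
Let $Q\in\mathcal Q_h$ and $x\in7Q$. The \emph{rank} $k_Q(x)$ is the number of different side lengths among the cubes $R\in\mathcal Q_h$ with $x\in7R$ and $\ell R\le\ell Q$.
\end{definition}

By \eqref{e.lambda}, the cubes $R$ in this definition satisfy
\begin{equation}\label{e.upperhalf}
\ell R\gtrsim\lambda(Q)^{-1/2}\ell Q,\qquad\text{and so}\qquad k_Q(x)\lesssim\log(2+\lambda(Q)).
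\end{equation}
For fixed $x$ and $h$, the rank is a strictly increasing function of $\ell Q$. Consequently, for fixed $h$ and $k$, the sets
\begin{equation}\label{e.E}
E_Q^k=\{x\in7Q:k_Q(x)=k\},\qquad Q\in\mathcal Q_h,
\end{equation}
have bounded overlap.

The next lemma contains all that we need to know about oscillation.

\begin{lemma}\label{l.key}
Assume \textup{(a)} or \textup{(b)}. Let $Q\in\mathcal Q_h$ and $0<\kappa\le1/2$. Let $f,g$ be Borel functions with $|g|\le\mathbf 1_Q$, $|f|\le\mathbf 1_{3\widehat Q\setminus3Q}$, and
\[
|\langle T_Qf,g\rangle|\ge\kappa(\ell Q)^s.
\]
Then each of the sets $\{g\ne0\}$ and $\{f\ne0\}$ contains a point at which $k_Q\le C\log^C(1/\kappa)$.
\end{lemma}

\subsection*{A conditional proof of Theorem~\ref{t.main}}
Let $x\in S\in\mathcal S$. The sets $3\widehat Q\setminus3Q$ with $Q\supset S$ partition the complement of $3S$, and a truncation $|x-y|>\varepsilon$ cuts through at most three of them. Therefore
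\begin{equation}\label{e.split}
T_{P,*}f(x)\le T_{P,*}(f\mathbf 1_{3S})(x)+\sum_{Q\in\mathcal Q}|T_Qf(x)|+CMf(x).
\end{equation}

Let $z$ be the center of $S$, and put $\Psi(x,y)=P(x,y)-P(z,y)$. Since $\lambda(S)\le1$, we have $|\nabla_y\Psi|\lesssim1/\ell S$ on $S\times3S$. Thus $|e^{i\Psi(x,y)}-e^{i\Psi(x,x)}|\lesssim|x-y|/\ell S$, which gives
\[
T_{P,*}(f\mathbf 1_{3S})(x)\le T_{0,*}(e^{iP(z,\cdot)}f\mathbf 1_{3S})(x)+CMf(x).
\]
Inequality \eqref{e.cotlar} and the bounded overlap of the cubes $3S$ now control the first term in \eqref{e.split}.

For the second term, we claim that
\begin{equation}\label{e.L2}
\|\mathbf 1_{E_Q^k}T_Q\mathbf 1_{E_Q^{k'}}\|_{L^2(\mu)\to L^2(\mu)}\lesssim\exp(-c(k+k')^c).
\end{equation}
By scaling, take $\ell Q=1$. Then $\mu(7Q)\lesssim1$, and the kernel of $T_Q$ is bounded by one. Suppose that the norm exceeds $\tau\in(0,1)$, and choose unit vectors $f,g\in L^2(\mu)$ which show this. Their parts of modulus greater than $C/\tau$ have $L^1$ norm at most $\tau/C$. Removing these parts changes $\langle T_Qf,g\rangle$ by at most $\tau/2$. After division by $C/\tau$, the remaining parts satisfy the hypotheses of Lemma~\ref{l.key} with $\kappa=c\tau^3$. Hence $k+k'\lesssim\log^C(2/\tau)$, and \eqref{e.L2} follows.

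Interpolate between \eqref{e.schur} and \eqref{e.L2}, and use the bounded overlap of the sets \eqref{e.E}. The result is
\[
\Bigl\|\sum_{Q\in\mathcal Q_h}\mathbf 1_{E_Q^k}|T_Q(\mathbf 1_{E_Q^{k'}}f)|\Bigr\|_{L^p(\mu)}\lesssim2^{-ch}\exp(-c(k+k')^c)\|f\|_{L^p(\mu)}.
\]
This is summable over $h\ge0$ and $k,k'\ge1$. \qed

\medskip
Lemma~\ref{l.key} is proved in \S\ref{s.basic}--\S\ref{s.remaining}. In those sections, $s>d-1$.

\section{Basic Inequalities}\label{s.basic}

\subsection{Sublevel Sets}

\begin{lemma}\label{l.sublevel}
Let $q\ne0$ be a real polynomial of degree at most $D$, and let $B$ be a ball of radius $r$. Then
\[
\mu\{x\in B:|q(x)|\le\varepsilon\textstyle\sup_B|q|\}\lesssim\varepsilon^cr^s,\qquad\varepsilon>0.
\]
\end{lemma}

\begin{proof}
We may assume that $r=\sup_B|q|=1$ and that $\varepsilon$ is small. Put $\beta=(s-d+1)/2\in(0,1/2]$ and $\varepsilon_j=\varepsilon^{\beta^j}$. All derivatives of $q$ are bounded on $3B$. At each point of $B$, some derivative of order at most $D$ has modulus at least $c>\varepsilon_D$.

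Suppose that $|q(x)|\le\varepsilon$. Let $j+1$ be the least order for which a derivative of that order exceeds $\varepsilon_{j+1}$ in modulus at $x$. Then $x$ lies in one of boundedly many sets
\[
Z=\{x\in B:|v(x)|\le t,\ |\partial_iv(x)|>t^\beta\},
\]
where $v$ is a derivative of $q$ of order $j$, and $t=\varepsilon_j$. On the $t$-neighborhood of $Z$ we have $|v|\lesssim t$ and $|\partial_iv|\ge t^\beta/2$. Every line in direction $e_i$ meets this neighborhood in length $\lesssim t^{1-\beta}$, because $v$ has at most $D$ intervals of monotonicity on the line. So $Z$ meets $\lesssim t^{1-\beta-d}$ cubes in a grid of mesh $t$, and $\mu(Z)\lesssim t^{1-\beta-d+s}=t^\beta$.
\end{proof}

We record two consequences. If $I\subset B$ and $\mu(I)\gtrsim r^s$, then
\begin{equation}\label{e.remez}
\sup_B|q|^2\lesssim\frac1{\mu(I)}\int_I|q|^2\,d\mu.
\end{equation}
If $r\lesssim1$ and $q(x,y)$ is a polynomial with $\sup_{B\times B}|q|=1$, then
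\begin{equation}\label{e.product}
(\mu\times\mu)\{(x,y)\in B\times B:|q(x,y)|\le\varepsilon\}\lesssim\varepsilon^c.
\end{equation}
Indeed, choose $y'\in B$ with $\sup_B|q(\cdot,y')|=1$. Outside a set of measure $\lesssim\varepsilon^{c}$ we have $|q(x,y')|>\varepsilon^{1/2}$, and for these $x$ we apply the lemma to $q(x,\cdot)$.

\subsection{The Model Form}\label{s.model}
Assume the hypotheses of Lemma~\ref{l.key}. By translation and dilation, we take $Q$ to have side length one and center zero. Write $P=\lambda\Phi$, where $\lambda$ is the power of two with $\lambda\le\lambda(Q)<2\lambda$, and put
\[
\delta=1/\lambda.
\]
Terms of $P$ which depend on one variable only can be absorbed into $f$ and $g$. After this, all coefficients of $\Phi$ are $O(1)$. Define
\[
\mathcal B(f,g)=\iint e^{i\lambda\Phi(x,y)}g(x)f(y)\,d\mu(x)\,d\mu(y).
\]

\begin{lemma}\label{l.local}
In any dyadic grid there are cubes $I_0,J_0\subset9Q$, with a common side length $\ell_0\le1$, for which the following holds. There are indices $a,b$ and a number $H$ such that
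\begin{equation}\label{e.hessian}
|\partial_{x_a}\partial_{y_b}\Phi|\ge H\quad\text{and}\quad\max_{i,j}|\partial_{x_i}\partial_{y_j}\Phi|\le3H\qquad\text{on }10I_0\times10J_0,
\end{equation}
and each of $\ell_0$, $H$ and $|\mathcal B(f\mathbf 1_{J_0},g\mathbf 1_{I_0})|$ is $\gtrapprox1$.
\end{lemma}

\begin{proof}
By \eqref{e.product}, there is $\varepsilon\gtrapprox1$ such that the subset of $7Q\times7Q$ on which $\max_{i,j}|\partial_{x_i}\partial_{y_j}\Phi|\le\varepsilon$ has measure at most $\kappa/4$. Take a power of two $\ell_0$ comparable to $c\min(\varepsilon,\kappa^{1/\eta})$. Split $f$ and $g$ according to the cubes of side length $\ell_0$.

The pairs of cubes on which the displayed maximum never exceeds $\varepsilon$ contribute at most $\kappa/4$ to $\langle T_Qf,g\rangle$. On each other pair, replace $K$ by a constant of modulus at most one. The total error is at most $C\ell_0^\eta\le\kappa/4$. There are $\lesssim\ell_0^{-2d}$ pairs, so one of them satisfies the lower bound for $\mathcal B$. At some point of this pair the maximum has a value $2H>\varepsilon$, attained for indices $a,b$. The third derivatives of $\Phi$ are bounded and $\ell_0\lesssim c\varepsilon$, whence \eqref{e.hessian}.
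\end{proof}

From now on we replace $f,g$ by $f\mathbf 1_{J_0},g\mathbf 1_{I_0}$. Note that $1\lessapprox\mu(I_0),\mu(J_0)\le1$. The situation is symmetric in the two variables. For cubes $I\subset I_0$ and $J\subset J_0$ of positive measure in the chosen grid, set
\[
G_I(y)=\frac1{\mu(I)}\int_Ie^{i\lambda\Phi(x,y)}g(x)\,d\mu(x),\qquad F_J(x)=\frac1{\mu(J)}\int_Je^{i\lambda\Phi(x,y)}f(y)\,d\mu(y).
\]

\subsection{An Estimate for Large Values}

\begin{lemma}\label{l.large}
Let $I\subset I_0$ have side length $r\ge\delta$ and satisfy $\mu(I)\gtrapprox r^s$. Suppose that $|G_I|\gtrapprox1$ on a set $Y\subset J_0$. Then $Y$ meets $\lessapprox\rho^{s+1-2d}$ dyadic cubes of side length $\rho=\delta/r$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a smooth bump which equals one on $3J_0$ and is supported in $5J_0$. Cut $I$ into $(r/\delta)^{d-1}$ columns of width $\delta$, parallel to $e_a$. Suppose that $x,x'$ lie in one column and $|x-x'|\ge6d\delta$. By \eqref{e.hessian}, the function $\psi=\Phi(x,\cdot)-\Phi(x',\cdot)$ satisfies $|\partial_{y_b}\psi|\ge H|x-x'|/2$ on $5J_0$. All its derivatives are $O(|x-x'|)$. Two integrations by parts give
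\[
\Bigl|\int e^{i\lambda\psi(y)}\chi(y)\,dy\Bigr|\lessapprox(1+\lambda|x-x'|)^{-2},
\]
and this bound is trivial when $|x-x'|<6d\delta$. A column is a row of cubes of side length $\delta$, each of mass at most $\delta^s$. So the integral of the right side over $x'$ in the column is $\lesssim\delta^s$. The Cauchy--Schwarz inequality in the sum over columns yields
\[
\int_{3J_0}|G_I(y)|^2\,dy\lessapprox\frac{(r/\delta)^{d-1}\delta^s}{\mu(I)}\lessapprox\rho^{s+1-d}.
\]

For any fixed $x_I\in I$, the function $e^{-i\lambda\Phi(x_I,\cdot)}G_I$ has gradient $\lesssim\lambda r=1/\rho$. Hence each point of $Y$ is the center of a ball in $3J_0$, of radius $\gtrapprox\rho$ and less than $\rho/2$, on which $|G_I|\gtrapprox1$. It follows that a $\rho$-separated subset of $Y$ has $\lessapprox\rho^{s+1-2d}$ elements.
\end{proof}

\subsection{Averages that Stay Large}
The following is the stopping argument for accretive functions from \cite{Christ} and \cite[\S2]{LV}, carried out with a parameter.

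\begin{lemma}\label{l.accretive}
Let $|f|\le\mathbf 1_{J_0}$, $|g|\le\mathbf 1_{I_0}$ and $|\mathcal B(f,g)|\ge2\gamma>0$. There are a point $x_0$ with $g(x_0)\ne0$ and a Borel set $Y\subset J_0$ with $\mu(Y)\ge\gamma$, such that every dyadic cube $I$ with $x_0\in I\subset I_0$ has positive measure and satisfies $|G_I|\ge\gamma$ on $Y$.
\end{lemma}

\begin{proof}
For $y\in J_0$, let $B_y$ be the union of the maximal dyadic cubes $I\subset I_0$ such that
\[
\Bigl|\int_Ie^{i\lambda\Phi(x,y)}g(x)\,d\mu(x)\Bigr|\le\gamma\mu(I).
\]
The integral over $I_0$ then has modulus at most $\gamma+\mu(\{g\ne0\}\setminus B_y)$. Integrating in $y$, we find that the Borel set of pairs $(x,y)$ with $g(x)\ne0$ and $x\notin B_y$ has $\mu\times\mu$ measure at least $\gamma$. Since $\mu(I_0)\le1$, one of its sections $Y=\{y:x_0\notin B_y\}$ has measure at least $\gamma$.
\end{proof}

\section{Additive Energy and the Main Case}\label{s.main}

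In this section we prove Lemma~\ref{l.key} for $s=d-1/2$. For a finite set $V\subset\R$, let
\[
\mathcal E_r(V)=\#\{(v_1,v_2,v_3,v_4)\in V^4:|v_1+v_2-v_3-v_4|\le r\}.
\]
We reduce the problem to the following statement on the line, which is proved in \S\ref{s.prog}.

\begin{lemma}\label{l.line}
Let $U\subset\R$, and let $\sigma$ be a measure which vanishes on every interval disjoint from $U$. Assume that $\sigma(\R)\gtrapprox1$, and that $\sigma(I)\lessapprox|I|^{1/2}$ for all intervals $I$. Let $\mathcal R$ be a finite set of powers of two such that
\begin{equation}\label{e.energy}
\mathcal E_r(V)\gtrapprox r^{1/2}|V|^4\qquad\text{for all }r\in\mathcal R\text{ and all finite }V\subset U.
\end{equation}
Then $|\mathcal R|\lesssim\log^C(1/\kappa)$.
\end{lemma}

\subsection{Selection of the Scales}
By symmetry, it suffices to treat $g$. Let $k$ be the least rank of a point of $\{g\ne0\}$. We may assume that $k$ exceeds a large multiple of $\log(1/\kappa)$.

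We normalize $Q$ as in \S\ref{s.model}, and choose the grid before applying Lemma~\ref{l.local}. Since $\kappa\le\mu(7Q)^2\lesssim4^{-h}$, every cube $R\in\mathcal Q_h$ satisfies $\mu(7R)\gtrapprox(\ell R)^s$. There are $3^d$ dyadic grids such that any cube is contained in a cube from one of them, with at most six times its side length; see \cite[Lemma~2.5]{HLP}. Apply this to the cubes $7R$ in the definition of rank, and recall \eqref{e.upperhalf}. For each $x$ with $g(x)\ne0$, one of the grids contains $\gtrsim k$ cubes $I\ni x$ with
\begin{equation}\label{e.dense}
\mu(I)\gtrapprox(\ell I)^s,\qquad\delta^{1/2}\lesssim\ell I\lesssim1.
\end{equation}
Split $g$ into $3^d$ parts according to this grid. At the cost of a factor $3^{-d}$ in $\kappa$, we may assume that one grid serves for all $x$. We use this grid in Lemma~\ref{l.local} and in all that follows.

Lemma~\ref{l.accretive} provides $x_0$ and $Y$, with $\mu(Y)\gtrapprox1$. Let $\mathcal R_0$ be the set of side lengths in $[\delta^{1/2},\ell_0]$ of the cubes $I\ni x_0$ in \eqref{e.dense}. This restriction removes $O(\log(1/\kappa))$ scales, so $|\mathcal R_0|\gtrsim k$.

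At the endpoint, $s+1-2d=-s$. By Lemma~\ref{l.large}, there is $\Lambda\lessapprox1$ such that, for every $r\in\mathcal R_0$, the set $Y$ meets at most $\Lambda\rho^{-s}$ cubes $J$ of side length $\rho=\delta/r$. Call such a cube \emph{heavy} if
\[
\mu(J)\ge\frac{\mu(Y)}{4\Lambda}\rho^s.
\]
For each $r$, the heavy cubes contain at least three quarters of the mass of $Y$. Let $Y'$ consist of the points of $Y$ which lie in a heavy cube for at least half of the scales $r\in\mathcal R_0$. By Chebyshev's inequality, $\mu(Y')\ge\mu(Y)/2$.

Now replace $f$ by $\mathbf 1_{Y'}\overline{G_{I_0}}/|G_{I_0}|$. For this function,
\[
\mathcal B(f,g)=\mu(I_0)\int_{Y'}|G_{I_0}|\,d\mu\gtrapprox1.
\]
Apply Lemma~\ref{l.accretive} with the variables exchanged. We obtain $\gamma\gtrapprox1$, a point $y_0\in Y'$, and a Borel set $X\subset I_0$ with $\mu(X)\ge\gamma$, such that
\begin{equation}\label{e.FJ}
|F_J(x)|\ge\gamma\qquad\text{for }x\in X\text{ and all dyadic }J\text{ with }y_0\in J\subset J_0.
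\end{equation}
Let $\mathcal R$ consist of those $r\in\mathcal R_0$ for which $y_0$ lies in a heavy cube of side length $\rho=\delta/r$, and for which
\begin{equation}\label{e.linear}
\lambda\rho^2=\delta/r^2\le c\gamma.
\end{equation}
As $r\ge\delta^{1/2}$, the last condition removes only $O(\log(1/\kappa))$ scales. Thus $|\mathcal R|\gtrsim k$. For $r\in\mathcal R$ we have $\delta\le\rho\le r\le\ell_0$.

\subsection{Projection to the Line}
Define
\[
u(x)=\partial_{y_b}\Phi(x,y_0),\qquad U=u(X),\qquad\sigma=u_*(\mu|_X).
\]
We verify the hypotheses of Lemma~\ref{l.line}. This gives $k\lesssim\log^C(1/\kappa)$, as required.

First, $\sigma(\R)\ge\gamma$. For $t\le1$, cover $I_0$ by $\lesssim t^{1-d}$ columns of width $t$ parallel to $e_a$. By \eqref{e.hessian}, the preimage under $u$ of an interval of length $t$ meets each column in a set of diameter $\lessapprox t$. Its measure is therefore $\lessapprox t^{1-d+s}=t^{1/2}$. For $t>1$ this bound is trivial.

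It remains to check \eqref{e.energy}. Fix $r\in\mathcal R$, and let $J\ni y_0$ be the heavy cube of side length $\rho=\delta/r$. Given a finite nonempty set $V\subset U$, choose points $x_v\in X$ with $u(x_v)=v$. Choose $|z_v|=1$ with $z_vF_J(x_v)>0$, and put
\[
G(y)=\frac1{|V|}\sum_{v\in V}z_ve^{i\lambda\Phi(x_v,y)}.
\]
By \eqref{e.FJ}, the $\mu$-average of $|G|$ over $J$ is at least $\gamma$. Since $|G|\le1$, the set $\{y\in J:|G(y)|\ge\gamma/2\}$ has measure $\gtrapprox\rho^s$. By the growth condition, it contains $\gtrapprox(\rho/\delta)^s$ points which are $\delta$-separated. As $|\nabla G|\lesssim1/\delta$, we conclude that the \emph{Lebesgue} measure of $\{y\in3J:|G(y)|\ge\gamma/4\}$ is
\[
\gtrapprox(\rho/\delta)^s\delta^d=\rho^dr^{1/2}.
\]

Replace each $\Phi(x_v,\cdot)$ by its first order Taylor polynomial at $y_0$. By \eqref{e.linear}, this changes $G$ by at most $\gamma/8$ on $3J$. On a line parallel to $e_b$, the new function has the form
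\[
\widetilde G(\xi)=\frac1{|V|}\sum_{v\in V}z_v'e^{iv\xi},\qquad|z_v'|=1,\quad\xi=\lambda(y-y_0)_b,
\]
and $|\xi|\le2/r$ inside $3J$. By Fubini's theorem, there is such a line on which $|\widetilde G|\ge\gamma/8$ for a set of $\xi\in[-2/r,2/r]$ of measure $\gtrapprox r^{-1/2}$.

The function $\omega(\xi)=\sin^2(\xi/2)/(\xi/2)^2$ is bounded below on $[-2,2]$. Its Fourier transform is bounded and is supported in $[-1,1]$. Expanding the fourth power, we obtain
\[
r^{1/2}\lessapprox r\int|\widetilde G(\xi)|^4\omega(r\xi)\,d\xi\lesssim|V|^{-4}\mathcal E_r(V).
\]
This is \eqref{e.energy}.

\subsection{Progressions}\label{s.prog}
We use four results about finite nonempty sets of integers. Here $\mathsf K\ge2$, the constants are absolute, and $mA$ denotes the $m$-fold sumset. The first three are in \cite[Chapters~2 and~6]{TV}, and the fourth follows from \cite[Theorem~1.1]{S}.
\begin{enumerate}
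\item (Balog--Szemer\'edi--Gowers) If $\mathcal E_0(A_0)\ge|A_0|^3/\mathsf K$, there is $A\subset A_0$ with $|A|\ge\mathsf K^{-C}|A_0|$ and $|A+A|\le\mathsf K^C|A|$.
\item (Pl\"unnecke--Ruzsa) If $|A+A|\le\mathsf K|A|$, then $|mA-nA|\le\mathsf K^{m+n}|A|$.
\item (Ruzsa) The set $A$ is covered by at most $|A+A'|/|A'|$ translates of $A'-A'$.
\item (Sanders) If $|A+A|\le\mathsf K|A|$, then $2A-2A$ contains a generalized arithmetic progression with at most $C\log^C\mathsf K$ generators and at least $\exp(-C\log^C\mathsf K)|A|$ elements.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{l.line}]
In this proof, $\mathsf L$ stands for a quantity $C\log^C(1/\kappa)$, which may change from line to line.

An $r$-separated set $V$ satisfies $\mathcal E_r(V)\le3|V|^3$. So \eqref{e.energy} implies that
\begin{equation}\label{e.cover}
U\text{ is covered by }\lessapprox r^{-1/2}\text{ intervals of length }r,\qquad r\in\mathcal R.
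\end{equation}
Let $r_0=\min\mathcal R$. Let $A_0$ be the set of integers $n$ for which $[nr_0,(n+1)r_0)$ has $\sigma$-measure at least $\kappa^Cr_0^{1/2}$. By \eqref{e.cover}, these intervals carry at least half of $\sigma$ when $C$ is large. The upper bound on $\sigma$ then gives
\begin{equation}\label{e.A0}
|A_0|\gtrapprox r_0^{-1/2},\qquad|A_0\cap I|\lessapprox|I|^{1/2}\quad\text{for intervals with }|I|\ge1.
\end{equation}
Choose one point of $U$ in each of these intervals, and apply \eqref{e.energy}. There are $\gtrapprox|A_0|^3$ quadruples in $A_0$ with $|n_1+n_2-n_3-n_4|\le3$. By the Cauchy--Schwarz inequality, no value of this sum occurs more often than zero. Hence $\mathcal E_0(A_0)\gtrapprox|A_0|^3$.

By (1), there is $A\subset A_0$ with $|A|\gtrapprox r_0^{-1/2}$ and $|A+A|\lessapprox|A|$. Let $\Gamma_0$ be the progression given by (4), and put $\Gamma=\Gamma_0-\Gamma_0\subset4A-4A$. We can write
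\[
\Gamma=\phi(\Pi\cap\Z^N),\qquad\Pi=\prod_{i=1}^N[-m_i,m_i],\qquad1\le N\le\mathsf L,
\]
where the $m_i$ are integers and $\phi:\R^N\to\R$ is linear. By (2) and (3), the set $A$ is covered by $e^{\mathsf L}$ translates of $\Gamma$. Also, $m\Gamma=\phi(m\Pi\cap\Z^N)$ is covered by $m^N$ translates of $\Gamma$. So (2) gives $|A+m\Gamma|\lessapprox m^N|A|$.

Consider the counting functions $\nu_m(t)=|m\Gamma\cap[-t,t]|$. By \eqref{e.A0}, for $t\ge1$ the set $A$ contains $\gtrapprox|A|t^{-1/2}$ points which are $3t$-separated. The translates of $m\Gamma\cap[-t,t]$ by these points are disjoint subsets of $A+m\Gamma$. Thus
\begin{equation}\label{e.nuupper}
\nu_m(t)\lessapprox m^Nt^{1/2},\qquad t\ge1.
\end{equation}
Put $\mathcal T=\{r/r_0:r\in\mathcal R\}$, and let $t\in\mathcal T$. By \eqref{e.cover}, at least $e^{-\mathsf L}t^{1/2}$ points of $A$ lie in a common interval of length $t$ and in a common translate of $\Gamma$. Subtracting one of them from all of them, we get
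\begin{equation}\label{e.nulower}
\nu_2(t)\ge e^{-\mathsf L}t^{1/2},\qquad t\in\mathcal T.
\end{equation}

Let $\Sigma_t=\{n\in2\Pi\cap\Z^N:|\phi(n)|\le t\}$, and let $W_t\subset\R^N$ be its linear span. These subspaces increase with $t$, so there are at most $N+1$ of them. The elements of $\mathcal T$ are powers of two. It is therefore enough to show that
\begin{equation}\label{e.span}
t_2\le e^{\mathsf L}t_1\qquad\text{if }t_1<t_2\text{ belong to }\mathcal T\text{ and }W_{t_1}=W_{t_2}.
\end{equation}

Choose $w\in\Sigma_{t_2}$ with $|\phi(w)|$ maximal, and let $t=\max(t_1,|\phi(w)|)$. Then $\nu_2(t)=\nu_2(t_2)$. By \eqref{e.nuupper} and \eqref{e.nulower}, we have $t_2\le e^{\mathsf L}t$. So we may assume that $t=|\phi(w)|>t_1$.

The segment from $0$ to $w$ lies in $W_{t_1}$, which has a basis contained in $\Sigma_{t_1}$. For $0\le\theta\le1$, round the coordinates of $\theta w$ in this basis to the nearest integers. This produces
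\[
n\in(N+2)\Pi\cap\Z^N\qquad\text{with}\qquad|\phi(n)-\theta\phi(w)|\le Nt_1/2.
\]
Let $\theta t$ run through the multiples of $(N+3)t_1$ in $[0,t]$. We obtain at least $t/((N+3)t_1)$ elements of $(N+2)\Gamma$ which are $3t_1$-separated. Adding $2\Gamma\cap[-t_1,t_1]$ to each of them shows that
\[
\nu_{N+4}\bigl((N+2)t\bigr)\ge\frac{t}{(N+3)t_1}\,\nu_2(t_1).
\]
By \eqref{e.nuupper}, the left side is at most $e^{\mathsf L}t^{1/2}$. By \eqref{e.nulower}, the right side is at least $e^{-\mathsf L}t\,t_1^{-1/2}$. Hence $t\le e^{\mathsf L}t_1$, and \eqref{e.span} follows.
\end{proof}

\section{The Remaining Cases}\label{s.remaining}

In the other two cases of Lemma~\ref{l.key} we prove that $\lambda\lessapprox1$. By \eqref{e.upperhalf}, all ranks are then $\lesssim\log(1/\kappa)$. We apply Lemma~\ref{l.local} with any grid.

\subsection{Above the Endpoint}
Let $s>d-1/2$. If $\delta>\ell_0$, there is nothing to prove. Otherwise, take $Y$ from Lemma~\ref{l.accretive}, and apply Lemma~\ref{l.large} with $I=I_0$. With $\rho=\delta/\ell_0$, we obtain
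\[
1\lessapprox\mu(Y)\lessapprox\rho^{2s+1-2d}.
\]
The exponent is positive, and so $\lambda\lessapprox1$.

\subsection{The Regular Case}
Assume (b). We follow the induction on scales of \cite{DJ,BLT}, with \eqref{e.remez} as the source of cancellation.

Since $T_Q\ne0$, the support of $\mu$ has diameter at least one. Christ's construction \cite[Theorem~11]{Christ} gives partitions $\mathcal C(r)$, $0<r\le1$, of $\supp\mu$ up to a null set, with the following properties. The partition $\mathcal C(r')$ refines $\mathcal C(r)$ for $r'\le r$, and each cell $I\in\mathcal C(r)$ has diameter at most $r$ and measure $\gtrsim r^s$. We regard $r$ as part of the data of a cell, and fix a point $z_I\in I$. For $I\in\mathcal C(r)$ and $J\in\mathcal C(\rho)$, define
\begin{gather*}
\Theta_I(y)=\frac1{\mu(I)}\int_Ie^{i\lambda(\Phi(x,y)-\Phi(z_I,y))}g(x)\,d\mu(x),\\
\mathcal N(I,J)=\sup_{B(z_J,2\rho)}|\Theta_I|+\rho\sup_{B(z_J,2\rho)}|\nabla\Theta_I|.
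\end{gather*}
Averages $\E$ over points or cells are taken with respect to normalized $\mu$.

\begin{lemma}\label{l.step}
There are constants $0<\vartheta<1$ and $L\ge2/\vartheta$ with the following property. Let $r,\rho\le\ell_0$ satisfy $3d^2\lambda Hr\rho=1/\vartheta$. Let $I\in\mathcal C(r)$ and $J\in\mathcal C(\rho)$ be contained in $4I_0$ and $4J_0$, respectively. Then
\[
\E_{J'}\,\mathcal N(I,J')^2\le(1-c)\,\E_{I'}\,\mathcal N(I',J)^2,
\]
where $I'$ runs over the cells of $\mathcal C(r/L)$ in $I$, and $J'$ over the cells of $\mathcal C(\rho/L)$ in $J$.
\end{lemma}

\begin{proof}
Until the last line, constants are independent of $\vartheta$ and $L$. Put $W^2=\E_{I'}\mathcal N(I',J)^2$. We have
\begin{equation}\label{e.children}
\Theta_I(y)=\E_{I'}\,e^{i\lambda(\Phi(z_{I'},y)-\Phi(z_I,y))}\Theta_{I'}(y).
\end{equation}
By \eqref{e.hessian}, it follows that $\rho|\nabla\Theta_I|\lesssim W/\vartheta$ on $B(z_J,2\rho)$. Hence
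\begin{equation}\label{e.N}
\mathcal N(I,J')\le|\Theta_I(y)|+\frac{CW}{\vartheta L},\qquad y\in J'.
\end{equation}

Fix a cell $J^*\in\mathcal C(\vartheta\rho)$ in $J$, and write $y^*=z_{J^*}$. Define a function on $I$ by
\[
w(x)=e^{i\lambda(\Phi(z_{I'},y^*)-\Phi(x,y^*))}\Theta_{I'}(y^*),\qquad x\in I'.
\]
Then $\E_{x\in I}|w(x)|^2\le W^2$. Let $Aw(y)=\E_{x\in I}\,e^{i\lambda\Phi(x,y)}w(x)$, and write
\[
\Box\Phi(x,x',y,y')=\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y').
\]
For $y\in J^*$ and $x\in I'$, we have $|\Theta_{I'}(y)-\Theta_{I'}(y^*)|\lesssim\vartheta\mathcal N(I',J)$ and $|\lambda\Box\Phi(x,z_{I'},y,y^*)|\le1/L$. So \eqref{e.children} gives
\begin{equation}\label{e.Aw}
|\Theta_I(y)|\le|Aw(y)|+C(\vartheta+1/L)W,\qquad y\in J^*.
\end{equation}

Consider $A$ as an operator between the normalized $L^2$ spaces of $I$ and $J^*$. For $x,x'\in I$ and $y,y'\in J^*$, we have $|\lambda\Box\Phi|\le1$. Averaging over these four variables,
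\[
\|A\|^4\le\|A^*A\|_{\mathrm{HS}}^2=\E\cos(\lambda\Box\Phi)\le1-\tfrac13\E(\lambda\Box\Phi)^2.
\]
Apply \eqref{e.remez} in each variable, and then use \eqref{e.hessian}:
\[
\E(\lambda\Box\Phi)^2\gtrsim|\lambda\Box\Phi(z_I,z_I+re_a,y^*,y^*+\vartheta\rho e_b)|^2\ge(\lambda Hr\vartheta\rho)^2=(3d^2)^{-2}.
\]
Thus $\|A\|\le1-c_0$ for some $c_0>0$. This holds for every $J^*$. Together with \eqref{e.N} and \eqref{e.Aw}, it yields
\[
\bigl(\E_{J'}\mathcal N(I,J')^2\bigr)^{1/2}\le\Bigl(1-c_0+C\vartheta+\frac C{\vartheta L}\Bigr)W.
\]
Choose $\vartheta$ small, and then $L$ large.
\end{proof}

Put $r_j=\ell_0L^{-j}$, and define $\rho_j$ by $3d^2\lambda Hr_j\rho_j=1/\vartheta$. Let $n\ge0$ be the least integer with $\rho_n>\ell_0$. Then $\lambda\lessapprox L^n$, so we may assume that $n\ge1$.

Fix cells $I^0\in\mathcal C(r_0)$ and $J^0\in\mathcal C(\rho_{n-1})$ which meet $I_0$ and $J_0$, respectively. For $0\le j\le n$, let $\mathcal N_j$ be the average of $\mathcal N(I,J)^2$ over $I\in\mathcal C(r_j)$ in $I^0$ and $J\in\mathcal C(\rho_{j-1})$ in $J^0$. Lemma~\ref{l.step} gives $\mathcal N_j\le(1-c)\mathcal N_{j+1}$. Also $\mathcal N_n\lesssim1$, because $|g|\le1$ and $\lambda Hr_n\rho_{n-1}\le1$. Consequently,
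\[
|\mathcal B(f\mathbf 1_{J^0},g\mathbf 1_{I^0})|\le\mathcal N_0^{1/2}\mu(I^0)\mu(J^0)\lesssim(1-c)^{n/2}\mu(I^0)\mu(J^0).
\]
Summation over $I^0$ and $J^0$ gives $1\lessapprox(1-c)^{n/2}$. Hence $n\lesssim\log(1/\kappa)$ and $\lambda\lessapprox1$.

This finishes the proof of Lemma~\ref{l.key}, and with it the proof of Theorem~\ref{t.main}.

\section{The Counterexamples}\label{s.examples}

Here we prove Theorem~\ref{t.sharp}. It suffices to obtain the growth and kernel estimates up to constant factors.

\subsection{Prescribing the Signs}

\begin{lemma}\label{l.crt}
Given signs $\sigma_{ij}=\sigma_{ji}\in\{\pm1\}$ for $1\le i<j\le N$, there are positive integers $q,a_1,\dots,a_N$ such that $\sigma_{ij}\cos(2\pi a_ia_j/q)\ge3/4$ for $i\ne j$.
\end{lemma}

\begin{proof}
Choose distinct primes $q_{ij}\ge5$ for $i<j$, and let $q$ be their product. Write $1/q=\sum_{i<j}c_{ij}/q_{ij}$, where $c_{ij}$ is an integer prime to $q_{ij}$. By the Chinese remainder theorem, we may prescribe every $a_l$ modulo every $q_{ij}$. Modulo $q_{ij}$, require that $a_i\equiv1$, that $a_l\equiv0$ for $l\ne i,j$, and that
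\[
c_{ij}a_j\equiv0\quad\text{if }\sigma_{ij}=1,\qquad c_{ij}a_j\equiv(q_{ij}-1)/2\quad\text{if }\sigma_{ij}=-1.
\]
All the other chosen primes divide $a_ia_j$. So $a_ia_j/q$ is congruent modulo one to $0$ or to $\frac12-\frac1{2q_{ij}}$, respectively. Finally, $\cos(\pi/5)>3/4$.
\end{proof}

For a large integer $m$, put
\begin{equation}\label{e.comb}
\lambda=\frac{2\pi m^2}q,\qquad w=\frac1{20\lambda},\qquad Z_i=\{x\in\R^d:mx_1\in a_i+q\Z\}.
\end{equation}
Suppose that $x,y\in[0,1]^d$ are within distance $w$ of $Z_i$ and $Z_j$, where $i\ne j$. Then $\lambda x_1y_1$ is within $1/4$ of $2\pi a_ia_j/q$, modulo $2\pi$. Therefore
\begin{equation}\label{e.sign}
\sigma_{ij}\cos(\lambda x_1y_1)\ge1/2.
\end{equation}

\subsection{The Cantor Construction}
Let $0<s<d-1/2$ and $\beta=4^{-d/s}<1/4$. Start with $[0,1]^d$. Divide each cube $Q$ of the construction into $4^d$ equal cells. The children of $Q$ are the closed cubes of side length $\beta\ell Q$ concentric with these cells. The natural measure on the limit set gives mass $(\ell Q)^s$ to $Q$.

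Choose pairwise disjoint cubes $R_1,R_2,\dots$ of the construction. The descendants of $R_n$ which lie $n$ generations below it are called \emph{terminal}. Outside the cubes $R_n$, let $\mu$ be the natural measure. Each terminal cube $Q$ will receive mass $(\ell Q)^s$, distributed as described below. Let $\mathcal G$ consist of the cubes of the construction which are not contained in a terminal cube.

For each child $Q'$, take a smooth bump $\varphi_{Q'}$ which equals one on $Q'$ and is supported in the interior of its cell. All these bumps are translates and dilates of one function. Label four of the children of $Q$ as $Q^1,\dots,Q^4$. Let $(e_{ij})$ be the symmetric $4\times4$ matrix with $e_{12}=e_{34}=1$, $e_{13}=e_{24}=-1$, and all other entries on or above the diagonal equal to zero. Its rows have sum zero. Set
\[
K=\sum_{Q\in\mathcal G}K_Q,\qquad K_Q(x,y)=(\ell Q)^{-s}\sum_{i,j=1}^4e_{ij}\varphi_{Q^i}(x)\varphi_{Q^j}(y).
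\]
The $K_Q$ have disjoint supports, on which $|x-y|\simeq\ell Q$. So $K$ satisfies the kernel estimates with $\eta=1$.

Consider the functions supported on $Q$ which are constant on its children and have $\mu$-mean zero. The operator with kernel $K_Q$ has norm $\lesssim1$, maps into this space, and annihilates its orthogonal complement. These spaces are mutually orthogonal. Hence all subsums of the $K_Q$ define uniformly bounded operators on $L^2(\mu)$. The kernel of $T_{0,\varepsilon}$ differs from such a subsum by $O(\varepsilon^{-s}\mathbf 1_{|x-y|\le C\varepsilon})$. Thus $\mathbf T<\infty$, provided that $\mu$ has growth $s$.

Fix $n$, and let $Q_1,\dots,Q_N$ be the terminal cubes in $R_n$, of side length $\ell$. The kernel has a constant value $K_{ij}=K_{ji}$ on $Q_i\times Q_j$, and $K_{ii}=0$. Each of the $n$ generations contributes equally to
\begin{equation}\label{e.n}
\sum_{i,j}|K_{ij}|\mu(Q_i)\mu(Q_j)\simeq n\,\mu(R_n).
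\end{equation}
Apply Lemma~\ref{l.crt} with signs such that $\sigma_{ij}K_{ij}=|K_{ij}|$, and take $m$ large in \eqref{e.comb}.

If $s\le d-1$, choose one hyperplane of $Z_i$ which meets $Q_i$. On its intersection with $Q_i$, place a rescaled copy of a fixed $s$-regular measure on $[0,1]^{d-1}$, with total mass $\ell^s$.

If $d-1<s<d-1/2$, spread the mass $\ell^s$ uniformly over the points of $Q_i$ within distance $w$ of $Z_i$. A ball of radius $r\in[q/m,\ell]$ receives mass $\lesssim\ell^{s-d}r^d\le r^s$. Since $w\simeq q/m^2$, a ball of radius $r\le q/m$ receives mass
\begin{equation}\label{e.growth}
\lesssim\ell^{s-d}\,\frac qm\,r^{d-1}\min(1,r/w)\lesssim\ell^{s-d}q^{1/2}r^{d-1/2}.
\end{equation}
As $s<d-1/2$, this is at most $r^s$ when $m$ is large.

A ball of radius $r$ meets boundedly many terminal cubes of side length at least $r$. The rest of its mass lies in boundedly many cubes of the construction which have side length $\simeq r$ and mass $\simeq r^s$. So $\mu(B(x,r))\lesssim r^s$. If $s\le d-1$, then $\mu$ is also $s$-regular, because the terminal pieces are uniformly regular and $\mu(Q)=(\ell Q)^s$ for $Q\in\mathcal G$.

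By \eqref{e.sign} and \eqref{e.n}, for small $\varepsilon$ we have
\[
\operatorname{Re}\,\langle T_{\lambda x_1y_1,\varepsilon}\mathbf 1_{R_n},\mathbf 1_{R_n}\rangle\gtrsim n\,\mu(R_n).
\]
This proves \eqref{e.fail}.

\begin{remark}
Take $q=\ell=1$ in \eqref{e.growth}. We obtain measures of growth $d-1/2$, up to a constant independent of $m$, on whose supports $\cos(\lambda x_1y_1)\ge1/2$. So the form $\mathcal B$ has no decay in $\lambda$ at the endpoint. These measures are thickened versions of the combs which are extremal for the uncertainty principle of Donoho--Stark \cite{DS}.
\end{remark}

\subsection{The Smooth Graph}
Let $d\ge2$ and $s=d-1$. Let $K(x,y)=(x_2-y_2)\|x-y\|^{-d}$, where $\|\cdot\|$ is the Euclidean norm. Choose disjoint cubes $R_n$, $n\ge2$, in the unit cube of the variables $x_2,\dots,x_d$. Divide $R_n$ into $n^{d-1}$ equal cells, and let the $Q_i$ be the concentric cubes of half the side length. Call $Q_i$ odd or even according to the position of its cell in the $x_2$ direction.

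If $Q_i$ is odd and $Q_j$ is even, let $\sigma_{ij}=\sigma_{ji}$ be the sign of $x_2-y_2$ on $Q_i\times Q_j$. Choose the other signs arbitrarily, and apply Lemma~\ref{l.crt}. When $m$ is large, there is $\psi_n\in C_c^\infty(R_n)$ which equals $a_i/m$ on $Q_i$ and satisfies $\|\psi_n\|_{C^n}\le2^{-n}$. Let $\mu$ be surface measure on the $C^\infty$ graph
\[
x_1=\sum_n\psi_n(x_2,\dots,x_d).
\]
The Riesz transforms are bounded on such a graph, so $\mathbf T<\infty$.

The part of the graph over $Q_i$ lies in $Z_i$. Let $g$ and $f$ be the indicators of the parts over the odd and the even cubes in $R_n$, respectively. With $\lambda$ as in \eqref{e.comb} and $\varepsilon$ small,
\[
\operatorname{Re}\,\langle T_{\lambda x_1y_1,\varepsilon}f,g\rangle\ge\frac12\iint|K(x,y)|g(x)f(y)\,d\mu(x)\,d\mu(y)\gtrsim|R_n|\log n.
\]
Since $\|f\|_{L^p(\mu)}\|g\|_{L^{p'}(\mu)}\le|R_n|$, we obtain \eqref{e.fail} once more. The proof of Theorem~\ref{t.sharp} is complete.

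\end{document}
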